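\documentclass[12pt,reqno]{amsart}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amssymb}
\usepackage{mathtools}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\bbZ}{\mathbb{Z}}
\DeclareMathOperator{\br}{Br}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Char}{char}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\cor}{cor}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}
\title{On the $7$-torsion of the Brauer group of a field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a field. We prove that the $7$-torsion of $\br(F)$ is generated by cyclic algebras of degree $7$. This was the first open prime case of a question of Albert. The proof rests on a relation in Milnor $K$-theory, which treats every prime $p$ with $[F(\mu_p):F]=4$ or $6$ and extends to Galois cohomology in all degrees.
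\end{abstract}

\maketitle

\section{Introduction}\label{sec:1}

The Brauer group $\br(F)$ of a field $F$ consists of the similarity classes of central simple $F$-algebras. It is a torsion group, and for $n$ invertible in $F$ its $n$-torsion $\br(F)[n]$ is the Galois cohomology group $H^{2}(F,\mu_n)$. Its most explicit elements are the classes of cyclic algebras, each of which is built from a cyclic extension of $F$ and one element of $F^{*}$.

In 1936 Albert \cite[p.~126]{Alb36} asked whether $\br(F)[n]$ is generated by cyclic algebras of degree dividing $n$. Generation by cyclic algebras is also Question~2 in Amitsur's survey \cite{Ami}. The answer is positive when $n$ is a power of the characteristic \cite[Chapter VII]{Alb}. By the theorem of Merkurjev and Suslin \cite{MS}, it is also positive when $F$ contains a primitive $n$-th root of unity. For a prime $p\neq\Char F$, the difficulty therefore lies in descending from $F(\mu_p)$ to $F$.

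Merkurjev \cite{Mer} carried out this descent in 1983 under the assumption $[F(\mu_p):F]\leq 3$, which always holds for $p\leq 3$. Vishne \cite{Vis} developed the method further. Building on his work, Matzri \cite{Mat} settled the case $p=5$ by showing that dihedral algebras of degree $5$ are cyclic. Very recently, Belmans and Van den Bergh \cite{BV} proved that all division algebras of degree $5$ are cyclic. Both arguments are particular to degree $5$.

The next case, $p=7$, is Problem~3.2 in the list of Auel, Brussel, Garibaldi and Vishne \cite{ABGV}. We solve it here.

\begin{theorem}\label{thm:1.1}
For every field $F$, the group $\br(F)[7]$ is generated by the classes of cyclic algebras of degree $7$.
\end{theorem}

Amitsur also asked whether every central simple algebra has an abelian splitting field (see \cite[Question 1]{Ami} and \cite[Problem 2.5]{ABGV}). Together with the results for $p\leq 5$, Theorem~\ref{thm:1.1} gives the following.

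\begin{corollary}\label{cor:1.2}
Over any field, a central simple algebra of exponent dividing $210$ is split by a finite abelian extension. In particular, it is similar to an abelian crossed product.
\end{corollary}

The prime $7$ enters the proof only through the degree of the cyclotomic extension. The general statement reads as follows.

\begin{theorem}\label{thm:1.3}
Let $F$ be a field and let $n$ be a power of a prime $p\geq 5$, $p\neq\Char F$. Assume that
\[
[F(\mu_n):F]\in\{1,2,3,4,6\}.
\]
Then $\br(F)[n]$ is generated by the classes of cyclic algebras of degree dividing $n$.
\end{theorem}

The new degrees are $4$ and $6$. For $n=5$ we recover Matzri's theorem on $\br(F)[5]$ without using the cyclicity of any algebra. The proof is effective: if $\Char F\neq 7$, an algebra of degree $7$ is similar to a tensor product of at most $27\cdot 6!$ cyclic algebras of degree $7$ (see Proposition~\ref{prp:5.2}). We do not settle Albert's question for all primes; the first prime left open is $11$.

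The method is not confined to the Brauer group. In Section~\ref{sec:6} we show that $H^{q+1}(F,\mu_7^{\otimes q})$ is generated by cup products of a Milnor symbol with a character, for all $q\geq 1$ (see Corollary~\ref{cor:6.2}). Section~\ref{sec:7} deals with abelian extensions of exponent $2$ or $3$ and of arbitrary degree.

\subsection{A relation between symbols.}\label{subsec:1.1}
Let $L/F$ be a field extension. We call an element of $K_2(L)$ an \emph{$F$-symbol} if it has the form $\{c,z\}$ with $c\in F^{*}$ and $z\in L^{*}$. When $L=F(\mu_n)$, the corestriction of the Brauer class attached to an $F$-symbol is cyclic. It is thus enough to know that $F$-symbols generate $K_2(L)/n$.

If $[L:F]\leq 3$, they generate $K_2(L)$ itself. This argument goes back to Bass and Tate \cite{BT} and is the source of the bound in Merkurjev's theorem. We go past that bound at the price of a factor $6$.

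\begin{theorem}\label{thm:1.4}
Let $F\subset E\subset L$ be fields with $[E:F]\leq 2$ and $[L:E]\leq 3$. For all $x,y\in L^{*}$, the element $6\{x,y\}\in K_2(L)$ is a sum of at most $27$ $F$-symbols. In particular, the cokernel of the product map
\[
F^{*}\otimes L^{*}\longrightarrow K_2(L)
\]
is killed by $6$.
\end{theorem}

A cyclic extension of degree $4$ or $6$ contains a quadratic subextension, and so Theorem~\ref{thm:1.4} applies to it. No assumption on the characteristic or on separability is needed.

\subsection{Outline of the proofs.}\label{subsec:1.2}
The basic observation is that $6\{u,v\}$ is a sum of $F$-symbols whenever
\[
u^{2},\quad u^{3},\quad v^{2},\quad v^{3}
\]
are linearly dependent over $F$ (see Theorem~\ref{thm:3.1}). Indeed, such a dependence writes $v$ as a quotient of two binomials in $t=u/v$, and the Steinberg relation for $t^2$ and $t^3$ takes care of these binomials.

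In the situation of Theorem~\ref{thm:1.4}, the Bass--Tate argument for $L/E$ reduces us to symbols $\{u,v\}$ with $u\in E^{*}$. Up to $E^{*}$ and $6$-torsion, the group $L^{*}$ is generated by elements $v$ with $v^{3}-v^{2}\in E$ (see Lemma~\ref{lem:4.1}). The three elements $u^{2}$, $u^{3}$ and $v^{3}-v^{2}$ then lie in $E$, which has dimension at most two over $F$. This supplies the required dependence.

Theorem~\ref{thm:1.3} follows from Theorem~\ref{thm:1.4} by the Merkurjev--Suslin theorem and the projection formula, in the same way as in \cite{Mer}. Theorem~\ref{thm:1.1} is the case $n=7$.

\section{Preliminaries}\label{sec:2}

\subsection{Conventions and notation.}\label{subsec:2.1}
For an abelian group $A$ and an integer $n\geq 1$, the kernel and the cokernel of multiplication by $n$ are written $A[n]$ and $A/n$. Tensor products of abelian groups are taken over $\bbZ$.

The absolute Galois group of a field $F$ is $G_F$, and $H^{i}(F,M)$ is the cohomology of a discrete $G_F$-module $M$. If $n$ is invertible in $F$ and $nM=0$, we put $M(j)\coloneqq M\otimes\mu_n^{\otimes j}$ for $j\geq 0$. We also set $\mu_n^{\otimes -1}\coloneqq\Hom(\mu_n,\bbZ/n)$.

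\subsection{Milnor $K$-theory.}\label{subsec:2.2}
We write $K_q(L)$ for the $q$-th Milnor $K$-group of a field $L$ and use additive notation for it. The symbol $\{x,y\}\in K_2(L)$ is bimultiplicative and satisfies
\begin{equation}\label{2.1}
\{x,1-x\}=0\ \ (x\neq 1),\qquad \{x,-x\}=0,\qquad \{x,y\}=-\{y,x\}
\end{equation}
(see \cite[\S 7.1]{GS}). In particular, $2\{x,x\}=0$.

Let $F\subset L$ be a subfield. Every integer multiple of an $F$-symbol is an $F$-symbol, and so is $\{z,c\}=\{c^{-1},z\}$ for $c\in F^{*}$. For $q\geq 1$ we define
\[
C_q(L/F)\coloneqq\coker\bigl(K_q(F)\otimes L^{*}\longrightarrow K_{q+1}(L)\bigr).
\]
Thus $C_1(L/F)$ is the quotient of $K_2(L)$ by the subgroup generated by the $F$-symbols.

\begin{lemma}\label{lem:2.1}
Let $s\in L^{*}$ and $c,d\in F$ with $c+ds\neq 0$. Then there are $\kappa\in F^{*}$ and an $F$-symbol $\sigma$ such that
\[
\{s,c+ds\}=\{s,\kappa\}+\sigma .
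\]
\end{lemma}

\begin{proof}
If $d=0$, take $\kappa=c$ and $\sigma=0$. If $c=0$, take $\kappa=-d$ and $\sigma=0$, which works because $\{s,-s\}=0$. Otherwise put $\lambda\coloneqq -d/c$, so that $c+ds=c(1-\lambda s)$. From $\{\lambda s,1-\lambda s\}=0$ we get $\{s,1-\lambda s\}=\{\lambda^{-1},1-\lambda s\}$. We take this for $\sigma$, and $\kappa=c$.
\end{proof}

The next lemma is well known (cf.~\cite{BT}, \cite{Mer}). We include the proof in order to count the symbols.

\begin{lemma}\label{lem:2.2}
If $[L:F]\leq 3$, then every symbol $\{x,y\}\in K_2(L)$ is a sum of at most three $F$-symbols.
\end{lemma}

\begin{proof}
We may assume $x\notin F$. The four elements $1,x,y,xy$ are linearly dependent over $F$, and so
\[
y(c'+d'x)=c+dx
\]
with $c,d,c',d'\in F$ not all zero. If one side vanished, then $c'+d'x=c+dx=0$, and $x\notin F$ would force all four coefficients to be zero. Hence $\{x,y\}=\{x,c+dx\}-\{x,c'+d'x\}$. By Lemma~\ref{lem:2.1} this equals $\{x,\kappa/\kappa'\}+\sigma-\sigma'$ with $\kappa,\kappa'\in F^{*}$ and $F$-symbols $\sigma,\sigma'$.
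\end{proof}

\begin{lemma}\label{lem:2.3}
If $C_1(L/F)$ is killed by an integer $N$, then $C_q(L/F)$ is killed by $N^{q}$ for all $q\geq 1$.
\end{lemma}

\begin{proof}
Applying the hypothesis to the first two entries of a symbol gives $N\cdot K_{q+1}(L)\subset K_1(F)\cdot K_q(L)$. The claim follows by induction on $q$.
\end{proof}

\subsection{Galois cohomology and cyclic algebras.}\label{subsec:2.3}
Let $n$ be invertible in $F$. Kummer theory attaches to $c\in F^{*}$ a class $(c)\in H^{1}(F,\mu_n)$ and identifies $H^{2}(F,\mu_n)$ with $\br(F)[n]$. For $\chi\in H^{1}(F,\bbZ/n)$, the cup product
\begin{equation}\label{2.2}
(c)\cup\chi\in\br(F)[n]
\end{equation}
is the class of a cyclic algebra whose degree is the order of $\chi$ (see \cite[\S 4.7]{GS}). We refer to the elements \eqref{2.2} as \emph{cyclic classes}. An integer multiple of a cyclic class is again cyclic.

Let $L/F$ be a finite separable extension. Restriction and corestriction satisfy
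\begin{equation}\label{2.3}
\cor(\res\alpha)=[L:F]\,\alpha,\qquad \cor(\res\alpha\cup\beta)=\alpha\cup\cor\beta
\end{equation}
(see \cite[\S\S 3.3--3.4]{GS}). Finally, we need the norm residue theorem.

\begin{theorem}[{\cite{MS} for $q=2$; Rost and Voevodsky \cite{Voe} in general}]\label{thm:2.4}
Let $L$ be a field and let $n$ be invertible in $L$. The map
\[
h\colon K_q(L)/n\longrightarrow H^{q}(L,\mu_n^{\otimes q}),\qquad \{x_1,\ldots,x_q\}\longmapsto (x_1)\cup\cdots\cup(x_q),
\]
is an isomorphism.
\end{theorem}

Our results on Brauer groups use only the case $q=2$.

\section{Main Technical Result}\label{sec:3}

The relation described in Section~\ref{subsec:1.2} is the case $(m,l)=(3,2)$ of the next statement.

\begin{theorem}\label{thm:3.1}
Let $L/F$ be any field extension and let $m>l\geq 1$ be integers. Let $u,v\in L^{*}$ satisfy
\begin{equation}\label{3.1}
\alpha u^{m}+\beta u^{l}=\gamma v^{m}+\delta v^{l}
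\end{equation}
for some $\alpha,\beta,\gamma,\delta\in F$, not all zero. Then $ml(m-l)\{u,v\}$ is a sum of at most three $F$-symbols in $K_2(L)$.
\end{theorem}

\begin{proof}
Put $N\coloneqq ml(m-l)$ and $t\coloneqq u/v$. We have $\{u,v\}=\{t,v\}+\{v,v\}$. The integer $N$ is even and $2\{v,v\}=0$, so
\begin{equation}\label{3.2}
N\{u,v\}=N\{t,v\}.
\end{equation}
Substituting $u=tv$ in \eqref{3.1} and dividing by $v^{l}$, we find
\begin{equation}\label{3.3}
v^{m-l}(\alpha t^{m}-\gamma)=\delta-\beta t^{l}.
\end{equation}

Suppose first that both sides of \eqref{3.3} vanish. Then $\gamma=\alpha t^{m}$ and $\delta=\beta t^{l}$. The four coefficients are not all zero, so $\alpha\neq 0$ or $\beta\neq 0$. In either case $t^{ml}\in F^{*}$, and $N\{t,v\}=\{t^{N},v\}$ is an $F$-symbol.

Suppose now that both sides of \eqref{3.3} are non-zero. Then
\[
(m-l)\{t,v\}=\{t,\delta-\beta t^{l}\}-\{t,\alpha t^{m}-\gamma\}.
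\]
After multiplication by $ml$ this becomes
\[
N\{t,v\}=m\{t^{l},\delta-\beta t^{l}\}-l\{t^{m},\alpha t^{m}-\gamma\}.
\]
We apply Lemma~\ref{lem:2.1} to the first term with $s=t^{l}$ and to the second with $s=t^{m}$. This yields $\kappa,\kappa'\in F^{*}$ and $F$-symbols $\sigma,\sigma'$ such that
\[
N\{t,v\}=\{t^{ml},\kappa/\kappa'\}+m\sigma-l\sigma'.
\]
Each of the three terms on the right is an $F$-symbol. In view of \eqref{3.2}, the theorem follows.
\end{proof}

\begin{remark}\label{rem:3.2}
For $(m,l)=(3,2)$ and general coefficients, \eqref{3.1} defines a plane cubic with a node at the origin, and $t$ is a coordinate on its normalization. The symbol $\{u,v\}$ on this curve has residues at closed points that need not be $F$-rational. However, these points are given by equations $t^{2}=c$ or $t^{3}=c$ with $c\in F^{*}$. This is the reason why multiplication by $6$ brings the residues into $F^{*}$.
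\end{remark}

\section{Cubic Trinomials and the Group $K_2$ of a Tower}\label{sec:4}

This section is devoted to Theorem~\ref{thm:1.4}. We begin by finding generators of $L^{*}$ that are adapted to Theorem~\ref{thm:3.1}.

\begin{lemma}\label{lem:4.1}
Let $L/E$ be a field extension of degree at most $3$ and let $z\in L^{*}$. Then there are $e\in E^{*}$ and $v_1,v_2\in L^{*}$ such that
\[
z^{6}=e\,(v_1/v_2)^{6}\qquad\text{and}\qquad v_i^{3}-v_i^{2}\in E\quad(i=1,2).
\]
\end{lemma}

\begin{proof}
Call $w\in L^{*}$ \emph{trinomial} if $w^{3}=Aw+B$ for some $A,B\in E$. We first show that $z=w_2/w_1$ with $w_1,w_2$ trinomial.

If $[L:E]\leq 2$, every element of $L^{*}$ is trinomial and we take $w_1=1$, $w_2=z$. Let $[L:E]=3$. The two $E$-linear forms $w\mapsto\Tr_{L/E}(w)$ and $w\mapsto\Tr_{L/E}(zw)$ on the three-dimensional space $L$ have a common zero $w_1\neq 0$. Put $w_2\coloneqq zw_1$. The characteristic polynomials of $w_1$ and $w_2$ are cubics without quadratic term, so both elements are trinomial.

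Next, let $w$ be trinomial, say $w^{3}=Aw+B$. We claim that there is $v\in L^{*}$ with
\begin{equation}\label{4.1}
(vw)^{6}\in E^{*}\qquad\text{and}\qquad v^{3}-v^{2}\in E.
\end{equation}
If $A=0$ then $w^{3}\in E$, and if $B=0$ then $w^{2}\in E$. In both cases $v=1$ satisfies \eqref{4.1}. If $AB\neq 0$, we put $v\coloneqq -B/(Aw)$. Then $vw\in E^{*}$ and
\[
v^{3}-v^{2}=v^{2}(v-1)=\frac{B^{2}}{A^{2}w^{2}}\cdot\frac{-(Aw+B)}{Aw}=-\frac{B^{2}}{A^{3}}\in E,
\]
which proves the claim.

Choose $v_i$ for $w_i$ as in \eqref{4.1}. Then $e\coloneqq (v_2w_2)^{6}/(v_1w_1)^{6}$ lies in $E^{*}$ and $z^{6}=e\,(v_1/v_2)^{6}$.
\end{proof}

\begin{proposition}\label{prp:4.2}
Let $F\subset E\subset L$ be fields with $[E:F]\leq 2$ and $[L:E]\leq 3$. For $u\in E^{*}$ and $z\in L^{*}$, the element $6\{u,z\}\in K_2(L)$ is a sum of at most nine $F$-symbols.
\end{proposition}

\begin{proof}
With $e,v_1,v_2$ as in Lemma~\ref{lem:4.1}, we have
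\begin{equation}\label{4.2}
6\{u,z\}=\{u,e\}+6\{u,v_1\}-6\{u,v_2\}.
\end{equation}
The symbol $\{u,e\}$ comes from $K_2(E)$. By Lemma~\ref{lem:2.2} for the extension $E/F$, it is a sum of at most three $F$-symbols.

Fix $i\in\{1,2\}$. The three elements $u^{3}$, $u^{2}$ and $v_i^{3}-v_i^{2}$ belong to $E$, and $\dim_FE\leq 2$. Hence
\[
\alpha u^{3}+\beta u^{2}=\gamma v_i^{3}-\gamma v_i^{2}
\]
for some $\alpha,\beta,\gamma\in F$, not all zero. Theorem~\ref{thm:3.1} with $(m,l)=(3,2)$ shows that $6\{u,v_i\}$ is a sum of at most three $F$-symbols. Thus each term on the right of \eqref{4.2} contributes at most three.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1.4}]
By Lemma~\ref{lem:2.2} for the extension $L/E$, we can write
\[
\{x,y\}=\{u_1,z_1\}+\{u_2,z_2\}+\{u_3,z_3\},\qquad u_j\in E^{*},\ z_j\in L^{*}.
\]
We multiply by $6$ and apply Proposition~\ref{prp:4.2} to each of the three terms. The statement about the cokernel follows because symbols generate $K_2(L)$.
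\end{proof}

\section{Main Application: Cyclic Algebras}\label{sec:5}

Let $F$ and $n$ be as in Theorem~\ref{thm:1.3}. Put $L\coloneqq F(\mu_n)$ and $d\coloneqq[L:F]$. The group $G_L$ acts trivially on $\mu_n^{\otimes -1}$, and we fix a generator $\omega\in H^{0}(L,\mu_n^{\otimes -1})$. Consider the homomorphism
\begin{equation}\label{5.1}
\Theta\colon K_2(L)\longrightarrow H^{2}(F,\mu_n)=\br(F)[n],\qquad \xi\longmapsto\cor\bigl(h(\xi)\cup\omega\bigr).
\end{equation}

\begin{lemma}\label{lem:5.1}
The map $\Theta$ is surjective. For all $x,y\in L^{*}$, the class $\Theta(\{x,y\})$ is a sum of at most $27$ cyclic classes.
\end{lemma}

\begin{proof}
Cup product with $\omega$ is an isomorphism $H^{2}(L,\mu_n^{\otimes 2})\to H^{2}(L,\mu_n)$. By Theorem~\ref{thm:2.4}, the map $\xi\mapsto h(\xi)\cup\omega$ therefore sends $K_2(L)$ onto $H^{2}(L,\mu_n)$. Since $d$ is prime to $n$, the first formula in \eqref{2.3} shows that $\cor\colon H^{2}(L,\mu_n)\to H^{2}(F,\mu_n)$ is onto. Hence $\Theta$ is surjective.

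For $c\in F^{*}$ and $z\in L^{*}$, the second formula in \eqref{2.3} gives
\begin{equation}\label{5.2}
\Theta(\{c,z\})=(c)\cup\chi_z,\qquad\text{where }\ \chi_z\coloneqq\cor\bigl((z)\cup\omega\bigr)\in H^{1}(F,\bbZ/n).
\end{equation}
So $\Theta$ takes $F$-symbols to cyclic classes.

The extension $L/F$ is abelian of degree $d\in\{1,2,3,4,6\}$. If $d\leq 3$, put $E\coloneqq F$. If $d=4$ or $6$, let $E$ be the fixed field of a subgroup of index two in $\Gal(L/F)$. In all cases $[E:F]\leq 2$ and $[L:E]\leq 3$. By Theorem~\ref{thm:1.4} and \eqref{5.2}, the class $6\,\Theta(\{x,y\})$ is a sum of at most $27$ cyclic classes. Multiplying by an inverse of $6$ modulo $n$, we obtain the same for $\Theta(\{x,y\})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1.3}]
By Lemma~\ref{lem:5.1}, the classes $\Theta(\{x,y\})$ generate $\br(F)[n]$, and each of them is a sum of cyclic classes. A cyclic class is represented by a cyclic algebra of degree dividing $n$.
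\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1.1}]
If $\Char F=7$, this is part of the classical theory of $p$-algebras (see \cite[Chapter VII]{Alb} or \cite[\S 9.1]{GS}). Otherwise $[F(\mu_7):F]$ divides $6$, and Theorem~\ref{thm:1.3} applies with $n=7$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:1.2}]
The group $\br(F)[210]$ is the direct sum of the groups $\br(F)[p]$ for $p=2,3,5,7$. Each of these is generated by cyclic algebras of degree $p$. For $p\leq 5$ this is the combination of the results of \cite{Alb,MS,Mer,Mat} recalled in the introduction (see also \cite[\S 3]{ABGV}), and for $p=7$ it is Theorem~\ref{thm:1.1}. An algebra $A$ of exponent dividing $210$ is therefore similar to a tensor product of finitely many cyclic algebras.

Each factor is split by a cyclic extension of $F$. The compositum $M$ of these extensions is abelian over $F$ and splits $A$. Consequently, $A$ is similar to a crossed product with respect to $M/F$.
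\end{proof}

The count in Lemma~\ref{lem:5.1} leads to a bound that does not depend on the field.

\begin{proposition}\label{prp:5.2}
Let $p\geq 5$ be a prime different from $\Char F$, with $[F(\mu_p):F]\in\{1,2,3,4,6\}$. Then every central simple $F$-algebra $A$ of degree $p$ is similar to a tensor product of at most $27\,(p-1)!$ cyclic algebras of degree $p$.
\end{proposition}

\begin{proof}
Rosset and Tate \cite{RT} proved that, over a field containing a primitive $p$-th root of unity, an algebra of degree $p$ is similar to a tensor product of at most $(p-1)!$ symbol algebras of degree $p$. Hence $\res[A]=h(\xi)\cup\omega$, where $\xi\in K_2(L)$ is a sum of at most $(p-1)!$ symbols. By \eqref{2.3} we have $d\,[A]=\Theta(\xi)$, and by Lemma~\ref{lem:5.1} this is a sum of at most $27\,(p-1)!$ cyclic classes. It remains to multiply by an inverse of $d$ modulo $p$.
\end{proof}

\begin{example}\label{ex:5.3}
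Every proper divisor of $12$ belongs to $\{1,2,3,4,6\}$. Thus, in characteristic different from $13$, the group $\br(F)[13]$ is generated by cyclic algebras of degree $13$ as soon as the $13$-th cyclotomic polynomial is reducible over $F$. This holds, for instance, if $13$ is a square in $F$.

If $F$ has characteristic $\ell>0$ and $p\neq\ell$, then $[F(\mu_p):F]$ divides the order of $\ell$ modulo $p$. So Theorem~\ref{thm:1.3} applies with $n=p$ to every prime $p\geq 5$ that divides $\ell^{4}-1$ or $\ell^{6}-1$.
\end{example}

\begin{remark}\label{rem:5.4}
Theorem~\ref{thm:1.1} concerns similarity classes. It does not decide whether every division algebra of degree $7$ is itself cyclic. For $p=11$ the cyclotomic degrees $5$ and $10$ occur, and Theorem~\ref{thm:1.4} covers neither of them.
\end{remark}

\section{Application II: Higher Galois Cohomology}\label{sec:6}

The argument of the previous section works in every degree and for more general coefficients.

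\begin{theorem}\label{thm:6.1}
Let $n$ be prime to $6$ and invertible in $F$. Let $L/F$ be a finite separable extension whose degree is prime to $n$ and for which $C_1(L/F)$ is killed by a power of $6$. Let $M$ be a finite $G_F$-module which is free over $\bbZ/n$ and on which $G_L$ acts trivially. Then for all $q\geq 1$ the map
\[
K_q(F)\otimes H^{1}(F,M(1))\longrightarrow H^{q+1}(F,M(q+1)),\qquad \eta\otimes\chi\longmapsto h(\eta)\cup\chi,
\]
is surjective. The assumptions on $L/F$ hold for every separable extension as in Theorem~\ref{thm:1.4}.
\end{theorem}

\begin{proof}
The degree $[L:F]$ is prime to $n$, so by \eqref{2.3} the corestriction
\[
H^{q+1}(L,M(q+1))\longrightarrow H^{q+1}(F,M(q+1))
\]
is onto. As a $G_L$-module, $M$ is a direct sum of copies of $\bbZ/n$. By Theorem~\ref{thm:2.4}, the source of this map is therefore generated by the classes $h(\xi)\cup\omega$ with $\xi\in K_{q+1}(L)$ and $\omega\in H^{0}(L,M)$.

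By Lemma~\ref{lem:2.3}, the group $C_q(L/F)$ is killed by a power of $6$, so $C_q(L/F)/n=0$. Hence it suffices to consider $\xi=\eta\cdot\{z\}$ with $\eta\in K_q(F)$ and $z\in L^{*}$. For such $\xi$, the projection formula gives
\[
\cor\bigl(h(\xi)\cup\omega\bigr)=h(\eta)\cup\cor\bigl((z)\cup\omega\bigr),
\]
and $\cor((z)\cup\omega)$ lies in $H^{1}(F,M(1))$. This proves surjectivity. The last assertion follows from Theorem~\ref{thm:1.4}, since the degree of such an extension divides $12$.
\end{proof}

\begin{corollary}\label{cor:6.2}
Let $F$ and $n$ be as in Theorem~\ref{thm:1.3}; for example, let $n=5$ or $7$ and let $F$ be any field in which $n$ is invertible. Then for all $q\geq 1$, the group $H^{q+1}(F,\mu_n^{\otimes q})$ is generated by the classes
\[
(c_1)\cup\cdots\cup(c_q)\cup\chi,\qquad c_i\in F^{*},\ \chi\in H^{1}(F,\bbZ/n).
\]
In particular, each of its elements vanishes over a finite abelian extension of $F$.
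\end{corollary}

\begin{proof}
We saw in the proof of Lemma~\ref{lem:5.1} that $L=F(\mu_n)$ is an extension as in Theorem~\ref{thm:1.4}. Apply Theorem~\ref{thm:6.1} with $M=\mu_n^{\otimes -1}$, so that $M(1)=\bbZ/n$ and $M(q+1)=\mu_n^{\otimes q}$. A finite sum of the displayed classes vanishes over the compositum of the cyclic extensions defined by the characters that occur in it.
\end{proof}

\section{Application III: Abelian Extensions of Exponent Two or Three}\label{sec:7}

We close with a second use of Theorem~\ref{thm:3.1}, in which the degree of the extension is unbounded.

\begin{theorem}\label{thm:7.1}
Let $\ell\in\{2,3\}$ and let $L/F$ be a Galois extension with group $G\cong(\bbZ/\ell)^{r}$, $r\geq 1$. Then $C_1(L/F)$ is killed by $36\,\ell^{2r-2}$. Consequently, for all $q\geq 1$ the map
\[
K_q(F)\otimes L^{*}\longrightarrow K_{q+1}(L)
\]
becomes surjective after inverting $6$, and Theorem~\ref{thm:6.1} applies to $L/F$.
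\end{theorem}

\begin{proof}
For a subgroup $H\subset G$, let $N_H\in\bbZ[G]$ be the sum of its elements. Put $h_j\coloneqq(\ell^{j}-1)/(\ell-1)$. The group $G$ has $h_r$ subgroups of index $\ell$, and each non-trivial element lies in exactly $h_{r-1}$ of them. Since $h_r-h_{r-1}=\ell^{r-1}$, we get
\[
\sum_{[G:H]=\ell}N_H=\ell^{r-1}+h_{r-1}N_G
\]
in $\bbZ[G]$. Therefore, for every $z\in L^{*}$, the power $z^{\ell^{r-1}}$ is a product of elements each of which lies in a subextension of degree at most $3$ over $F$. By bimultiplicativity, it suffices to show that $36\{y,y'\}$ vanishes in $C_1(L/F)$ for any two such elements $y$ and $y'$.

Lemma~\ref{lem:4.1}, applied to $F(y)/F$ and to $F(y')/F$, gives
\[
y^{6}=c\,(u_1/u_2)^{6},\qquad (y')^{6}=c'\,(v_1/v_2)^{6},
\]
where $c,c'\in F^{*}$ and all the elements $u_i^{3}-u_i^{2}$ and $v_j^{3}-v_j^{2}$ lie in $F$. In $C_1(L/F)$ we thus have
\[
36\{y,y'\}=\{y^{6},(y')^{6}\}=36\sum_{i,j=1}^{2}(-1)^{i+j}\{u_i,v_j\}.
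\]
Any two elements of $F$ are linearly dependent over $F$. Hence each pair $(u_i,v_j)$ satisfies a relation \eqref{3.1} with $(m,l)=(3,2)$, and $6\{u_i,v_j\}$ vanishes in $C_1(L/F)$ by Theorem~\ref{thm:3.1}. This proves the first assertion. The others follow from Lemma~\ref{lem:2.3} and from $[L:F]=\ell^{r}$.
\end{proof}

\end{document}
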